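\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[a4paper,textwidth=16.5cm,textheight=24cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diff}{\mathop{}\!\mathrm d}
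\newcommand{\rmin}{\underline r}
\newcommand{\rmax}{\overline r}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}.\quad}

\begin{document}

\title[Minimality of geodesics for weak Sobolev metrics]{Minimality of geodesics for weak Sobolev metrics on diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a right-invariant Sobolev metric of order $s$ on the diffeomorphism group of a closed $d$-dimensional manifold. For $s\le d/2+1$ the metric is weak, and the Gauss lemma does not show that its geodesics, the smooth solutions of the EPDiff equation, are shortest paths. We prove that they are the unique minimizers for short times, and that they minimize among nearby paths up to the first conjugate point, whenever $s\ge1$, or $d=1$ and $s>1/2$. This range is optimal, because the geodesic distance is known to vanish outside it. It contains the $H^1$ metric in every dimension and the $H^2$ metric used in image registration. For $s\ge1$ the competitors may be arbitrary fields of finite energy, and for $s>1$ minimizers exist in this larger class for every endpoint. The argument regards the volume as a solution of a continuity equation with reaction. Its two-time representation gives a flow whose trajectories may be born and die, and we prove a quadratic isoperimetric inequality for closed flows of this kind.
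\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we determine for which right-invariant Sobolev metrics on a diffeomorphism group the geodesics are shortest paths. Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$ with volume measure $\diff x$. Let $\fX$ be the space of smooth vector fields on $M$, and $\langle\cdot,\cdot\rangle$ the $L^2$ product. We fix $s\ge0$ and a continuous symmetric linear operator $A\colon\fX\to\fX$ such that $(v,v')_A\coloneqq\langle Av,v'\rangle$ defines a norm $\|\cdot\|_A$ equivalent to the $H^s$ norm. The model case is $A=(1+\nabla^*\nabla)^s$. The action of a time-dependent field and the geodesic distance between isotopic diffeomorphisms are
\begin{equation}\label{eq:dist}
\cA(v)\coloneqq\int_0^T\|v_t\|_A^2\diff t,\qquad \sd(f,h)\coloneqq\inf\int_0^T\|v_t\|_A\diff t=\inf\sqrt{T\cA(v)}.
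\end{equation}
The infima run over the smooth fields $v$ whose flow $\psi$ satisfies $\psi_T\circ f=h$. Here and below, a \emph{smooth field} may have finitely many jumps in time. A \emph{geodesic} is a solution $u\in C^\infty([0,T_0];\fX)$ of the EPDiff equation
\begin{equation}\label{eq:epdiff}
\frac{\diff}{\diff t}\langle Au_t,\zeta\rangle=\langle Au_t,[u_t,\zeta]\rangle\quad\text{for every }\zeta\in\fX,\qquad[u,\zeta]\coloneqq\nabla_u\zeta-\nabla_\zeta u .
\end{equation}
Its flow is denoted by $\varphi$. For $A=1-\partial_x^2$ on the circle, \eqref{eq:epdiff} is the Camassa--Holm equation. In dimensions two and three it underlies large deformation image registration, where a standard choice is $s=2$ \cite{BMTY}. In the model case with $s\ge1/2$, every smooth initial velocity generates a geodesic \cite{EK,BBCEK}.

\medskip
\noindent{\bf Minimizing geodesics.} For $s>d/2+1$ the metric is a strong Riemannian metric on the group of $H^s$ diffeomorphisms. Short geodesics then minimize by the Gauss lemma, and Bruveris and Vialard \cite{BV} proved that any two points in a connected component are joined by a shortest path.

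For $s\le d/2+1$ the metric is weak. The method of Ebin and Marsden \cite{EM} still produces normal neighbourhoods in a finer topology, and the Gauss lemma compares a geodesic with the paths that stay in such a neighbourhood; see \cite{CK,EK} for the circle. However, a path can leave a normal neighbourhood after an arbitrarily short length, and this can really produce shortcuts. The distance $\sd$ vanishes identically for $s=0$ \cite{MM}, for $d=1$ and $s\le1/2$ \cite{BBHM}, and for $d\ge2$ and $s<1$ \cite{JM}. No nonconstant geodesic minimizes in these cases. The distance is nondegenerate \cite{MM,BBHM} in the remaining range
\begin{equation}\label{eq:range}
s\ge1,\qquad\text{or}\qquad d=1\ \text{ and }\ s>\tfrac12 .
\end{equation}

Minimality against all paths has been proved for some special weak metrics. Brenier \cite{Bre} obtained it for the $L^2$ metric on volume-preserving maps. The homogeneous $\dot H^1$ metric reduces to the geometry of a sphere \cite{KLMP}. Gallou\"et and Vialard \cite{GV} treated the Camassa--Holm equation on the circle by lifting diffeomorphisms to a cone. This approach was extended to the $H(\dv)$ metric on convex domains by Gallou\"et, Natale and Vialard \cite{GNV}. Di Marino, Natale, Tahraoui and Vialard \cite{DNTV} also constructed relaxed minimizers for the $H^1$ metric on an interval. These results on minimality rely on an isometric embedding into an $L^2$ space of maps, and the embeddings in question do not cover the full $H^1$ metric in dimension $d\ge2$ or other Sobolev orders. To our knowledge, the problem has remained open for the $H^1$ and $H^2$ metrics in every dimension $d\ge2$. A related obstacle is pointed out in \cite{DNTV}: a field of finite action has unbounded divergence in general, so the theory of DiPerna and Lions \cite{DL} does not assign a flow to it.

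\medskip
\noindent{\bf Our contribution.} We prove minimality in the whole range \eqref{eq:range}. The starting point is the work of Almi and Sodini \cite{AS} on the equation $\partial_t\mu+\dv(v\mu)=w\mu$. They let trajectories be born and die, and compare a solution at two arbitrary times along the trajectories that are alive at both. We apply this idea to the constant curve $\mu_t=\diff x$, which solves the equation with $w=\dv v$. Every $v\in L^2(0,T;H^1)$ then has a canonical \emph{two-time flow} (Lemma~\ref{le:flow}). It consists of maps $X_{\tau\to t}$, defined on the sets $E_{\tau\to t}\subset M$ of points that survive from time $\tau$ to time $t$, and it satisfies
\begin{equation}\label{eq:twotime}
(X_{\tau\to t})_\sharp\big(W_{\tau\to t}\one_{E_{\tau\to t}}\diff x\big)=\one_{E_{t\to\tau}}\diff x,\qquad W_{\tau\to t}\coloneqq\exp\int_\tau^t(\dv v_\rho)(X_{\tau\to\rho})\diff\rho .
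\end{equation}
For $s\ge1$ and a diffeomorphism $h$ isotopic to the identity, our class of competitors is
\[
\cV_T(h)\coloneqq\big\{v\in L^2(0,T;H^s):\ X_{0\to T}=h\ \text{ a.e.\ on }E_{0\to T}\big\}.
\]
A smooth field belongs to $\cV_T(h)$ exactly when its flow ends at $h$. For $s<1$ we let $\cV_T(h)$ consist of these smooth fields only. As usual, a time $T$ is \emph{conjugate} along a geodesic if the second variation of the action on $[0,T]$, recalled in \eqref{eq:index}, has a nontrivial kernel.

\begin{theorem}[Minimality of geodesics]\label{thm:main}
Assume \eqref{eq:range}. Let $u$ be a geodesic on $[0,T_0]$ with flow $\varphi$, and let $T\in(0,T_0]$.
\begin{enumerate}
\item There is a constant $K$, independent of $T$, such that
\begin{equation}\label{eq:main}
\cA(v)-\cA(u)\ge(1-KT)\,\cA(v-u)\qquad\text{for every }v\in\cV_T(\varphi_T).
\end{equation}
In particular, if $KT<1$, then $u$ is the unique minimizer of $\cA$ in $\cV_T(\varphi_T)$ and
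\[
\sd(\id,\varphi_T)=T\|u_0\|_A .
\]
\item Suppose that no time in $(0,T]$ is conjugate. Then there is $\eps>0$ such that
\[
\cA(v)-\cA(u)\ge\eps\,\cA(v-u)\qquad\text{for every }v\in\cV_T(\varphi_T)\text{ with }\cA(v-u)<\eps .
\]
Moreover, $\cA(v)>\cA(u)$ for every smooth $v\in\cV_T(\varphi_T)\setminus\{u\}$ whose flow $\psi$ satisfies $\sup_t\sd(\psi_t,\varphi_t)<\eps$.
\item If some time in $(0,T)$ is conjugate, then there are smooth $v\in\cV_T(\varphi_T)$, arbitrarily close to $u$, with $\cA(v)<\cA(u)$.
\end{enumerate}
\end{theorem}

Together with the vanishing theorems quoted above, this shows that \emph{short geodesics minimize length if and only if the geodesic distance is nondegenerate}. Item (3) is the classical necessary condition of Jacobi, included to show that (2) is sharp. The class $\cV_T(h)$ is also large enough for the direct method.

\begin{theorem}[Existence of minimizers]\label{thm:exist}
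Let $s>1$ and let $F\colon M\times M\to[0,\infty]$ be lower semicontinuous. Then $\cA+\cD_F$ attains its infimum on $L^2(0,T;H^s)$, where
\[
\cD_F(v)\coloneqq\int_{E_{T\to0}}F\big(X_{T\to0}(y),y\big)\diff y .
\]
In particular, $\cA$ has a minimizer in $\cV_T(h)$ for every $h$ isotopic to the identity.
\end{theorem}

For continuous images $I_0,I_1$, the choice $F(x,y)=|I_0(x)-I_1(y)|^2$ extends the registration functional of \cite{BMTY} to all fields of finite action. Like the existence theorems of \cite{Bre,GNV}, Theorem~\ref{thm:exist} concerns a relaxed problem. By Theorem~\ref{thm:main}, the minimizer in $\cV_T(h)$ is the classical one when $h$ is the endpoint of a short geodesic. We do not claim that the relaxed and the classical infima agree for distant endpoints. The following example shows what a competitor can do.

\begin{example}\label{ex}
Let $M=\R/\ell\Z$, $A=1-\partial_x^2$ and $T=1$. For an integer $n\ge1$ put $\delta\coloneqq\ell/n$ and $\vartheta(t)\coloneqq\cos^2(\pi t/2)$. Let $v_t$ be the $\delta$-periodic function that is affine on $[0,\delta\vartheta(t)]$ and on $[\delta\vartheta(t),\delta]$, with
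\[
v_t(0)=v_t(\delta)=0,\qquad v_t(\delta\vartheta(t))=\delta\vartheta'(t).
\]
Then $|v|\le\pi\delta/2$ and
\[
\int_M|\partial_xv_t|^2\diff x=\ell\,\frac{\vartheta'(t)^2}{\vartheta(t)(1-\vartheta(t))}=\pi^2\ell,
\]
so $\cA(v)\to\pi^2\ell$ as $n\to\infty$. For $x\in(0,\delta)$ we have $X_{0\to t}(x)=\vartheta(t)x$ and $W_{0\to t}(x)=\vartheta(t)$. Thus all the initial volume has disappeared at time $1$, and has been replaced by volume born at the points of $\delta\Z$. The set $E_{0\to1}$ is negligible, and $v\in\cV_1(h)$ for every $h$.
\end{example}

\medskip
\noindent{\bf Outline of the proof.} We write a competitor as $v=u+\varphi_{t*}\xi$, so that the flow of $\xi$ is a closed loop. By conservation of momentum,
\[
\cA(v)-\cA(u)=\cA(v-u)+2\int_0^T\langle Au_0,\xi_t\rangle\diff t .
\]
The last term is linear in $\xi$, but on closed loops it satisfies a quadratic bound (Proposition~\ref{prop:iso}). To see this, we split it into the contributions of single trajectories, each weighted by its volume. The least volume that a trajectory has during $[0,T]$ travels around a closed curve, and contributes at most the square of a length. The remaining volume must be created or destroyed on the way, and this is paid for by $\|\dv\xi\|_{L^2}$. Trajectories that are born or die have least volume zero, so nothing needs to be known about their endpoints. For small loops the same decomposition identifies the leading term with the second variation, which gives item (2). On the circle with $1/2<s<1$ the divergence is not controlled, and we use Young integration instead.

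\medskip
\noindent{\bf Perspectives.} The metric completion of the group for $d\ge2$ and $1\le s<d/2+1$ is not identified here. That would require knowing how much information about collapsed volume the distance retains. It would also be interesting to treat geodesics whose momentum is concentrated on a submanifold.

\medskip
\noindent{\bf Plan of the paper.} In Section~\ref{s:prelim} we recall the superposition principle and the second variation. Section~\ref{s:flow} constructs the two-time flow and proves a stability property. The isoperimetric inequality is the subject of Section~\ref{s:iso}. The two theorems are proved in Section~\ref{s:proof}, which ends with some consequences and limitations.

\section{Preliminaries and notation}\label{s:prelim}

We embed $M$ isometrically in some $\R^N$ and regard tangent fields as $\R^N$-valued maps. We write $|x-y|$ for the Euclidean distance and $|E|$ for the volume of $E\subset M$. The derivative of $m\colon M\to\R^N$ in the direction $\xi$ is $Dm[\xi]$; if $m\in\fX$, its tangential part is $\nabla_\xi m$. We abbreviate $L^2H^\sigma\coloneqq L^2(0,T;H^\sigma)$. Let $(e_i)$ be an $L^2$-orthonormal basis of eigenfields of $\nabla^*\nabla$, ordered by eigenvalue, and let $P_j$ be the projection onto the span of $e_1,\dots,e_j$. Then
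\begin{equation}\label{eq:proj}
\|1-P_j\|_{H^\sigma\to H^{\sigma'}}\to0\quad\text{as }j\to\infty,\qquad\sigma>\sigma' .
\end{equation}

\subsection{Superposition in the cone}
We keep close to the notation of \cite{AS}. The cone $\fC[\R^N]$ consists of the pairs $[x,r]$ with $x\in\R^N$ and $r\ge0$, all pairs with $r=0$ being identified. The squared distance between $[x_0,r_0]$ and $[x_1,r_1]$ is $r_0^2+r_1^2-2r_0r_1\cos(|x_0-x_1|\wedge\pi)$. Closed bounded subsets of the subcone $\fC[M]$ are compact. For a continuous curve $\gamma=[x_\gamma,r_\gamma]$ on $[0,T]$ we put
\[
k_\gamma\coloneqq r_\gamma^2,\qquad O_\gamma\coloneqq\{t:r_\gamma(t)>0\},\qquad\rmin(\gamma)\coloneqq\min r_\gamma,\qquad\rmax(\gamma)\coloneqq\max r_\gamma .
\]
Expressions with a factor $r_\gamma$ or $k_\gamma$ are set to zero outside $O_\gamma$. If $\gamma$ is of class $AC^2$, then $r_\gamma\in H^1(0,T)$, the curve $x_\gamma$ is locally absolutely continuous on $O_\gamma$, and the integral of the squared metric speed is
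\[
\cF(\gamma)\coloneqq\int_0^T\big(|r_\gamma'|^2+r_\gamma^2|x_\gamma'|^2\big)\diff t,
\]
see \cite[Lemma 8.1]{LMS}. Extended by $\infty$ to the other curves, $\cF$ is lower semicontinuous for uniform convergence.

\begin{theorem}[{Superposition principle, \cite[Theorem 1.1]{AS}}]\label{thm:AS}
Let $v,w$ be Borel on $[0,T]\times\R^N$. Let $(\mu_t)$ be a narrowly continuous curve of finite non-negative measures that solves $\partial_t\mu+\dv(v\mu)=w\mu$ in distributions, with $\int_0^T\int(|v|^2+|w|^2)\diff\mu_t\diff t<\infty$. Then there is a probability measure $\eta$ on $C([0,T];\fC[\R^N])$, concentrated on $AC^2$ curves with
\begin{equation}\label{eq:char}
x_\gamma'=v_t(x_\gamma),\qquad k_\gamma'=w_t(x_\gamma)\,k_\gamma\qquad\text{a.e.\ in }O_\gamma,
\end{equation}
such that for every $t\in[0,T]$ and every Borel $f\ge0$
\begin{equation}\label{eq:marg}
\int f(x_\gamma(t))\,k_\gamma(t)\diff\eta(\gamma)=\int f\diff\mu_t .
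\end{equation}
\end{theorem}

For compactly supported solutions a version of this theorem goes back to \cite{BCFR}. If $v\in L^2H^1$, it applies to $\mu_t=\diff x$ and $w=\dv v$, with $v$ and $w$ extended by zero outside $M$. We call \emph{representation of $v$} any finite measure $\eta$ on $AC^2$ curves that satisfies \eqref{eq:char} and \eqref{eq:marg} for these data. By \eqref{eq:marg}, this notion does not depend on the Borel representatives of $v$ and $w$, and $\eta$-a.e.\ curve lies in $\fC[M]$. Moreover,
\begin{equation}\label{eq:energy}
\int\!\!\int_0^Tr_\gamma^2|x_\gamma'|^2\diff t\diff\eta=\int_0^T\|v_t\|_{L^2}^2\diff t,\qquad\int\!\!\int_0^T|r_\gamma'|^2\diff t\diff\eta=\frac14\int_0^T\|\dv v_t\|_{L^2}^2\diff t .
\end{equation}

\subsection{Momentum and second variation}
Let $s>1/2$, let $u$ be a geodesic on $[0,T_0]$, and put $m\coloneqq Au_0$. By \eqref{eq:epdiff}, $\|u_t\|_A$ is constant. The push-forwards $\varphi_{t*}\zeta\coloneqq(D\varphi_t\,\zeta)\circ\varphi_t^{-1}$ and their inverses are bounded on $(H^s,\|\cdot\|_A)$ by a constant $\Lambda$, uniformly in $t\in[0,T_0]$. Since $\partial_t\varphi_{t*}\zeta=-[u_t,\varphi_{t*}\zeta]$, equation \eqref{eq:epdiff} gives the usual conservation law
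\[
(u_t,\varphi_{t*}\zeta)_A=\langle m,\zeta\rangle,
\]
first for $\zeta\in\fX$ and then for $\zeta\in H^s$ by density. Expanding the square, we obtain
\begin{equation}\label{eq:identity}
\cA(v)-\cA(u)=\cA(v-u)+2\int_0^T\langle m,\xi_t\rangle\diff t\qquad\text{if }v_t=u_t+\varphi_{t*}\xi_t,\quad\xi\in L^2H^s .
\end{equation}

The bilinear forms
\[
B(\theta,\zeta)\coloneqq\langle m,\nabla_\theta\zeta\rangle,\qquad\omega(\zeta,\theta)\coloneqq B(\zeta,\theta)-B(\theta,\zeta)=\langle m,[\zeta,\theta]\rangle
\]
are bounded on $H^{1/2}\times H^{1/2}$. For $\zeta\in H^1_0(0,T;H^s)$, with time derivative $\zeta'$, we set
\begin{equation}\label{eq:index}
\cI_T(\zeta)\coloneqq\int_0^T\|\varphi_{t*}\zeta'_t\|_A^2\diff t-Q(\zeta),\qquad Q(\zeta)\coloneqq\int_0^T\omega(\zeta_t,\zeta'_t)\diff t=-2\int_0^TB(\zeta'_t,\zeta_t)\diff t .
\end{equation}
This is the index form of the variation $D\varphi_t\,\zeta_t$, in the left-translated form used by Misio\l ek and Preston \cite{MP}. The next lemma is the standard Jacobi theory for it.

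\begin{lemma}[Conjugate times]\label{le:conj}
If no time in $(0,T]$ is conjugate, then there is $\delta>0$ such that $\cI_{T'}(\zeta)>0$ for all $T'\le\min\{T+\delta,T_0\}$ and all $\zeta\ne0$. If some time in $(0,T)$ is conjugate, then $\cI_T$ takes a negative value.
\end{lemma}

\begin{proof}
Since $H^1(0,T;H^s)$ embeds compactly in $L^2H^{1/2}$, the form $Q$ is sequentially weakly continuous. Hence
\[
\lambda(T)\coloneqq\max\Big\{Q(\zeta):\ \zeta\in H^1_0(0,T;H^s),\ \int_0^T\|\varphi_{t*}\zeta'_t\|_A^2\diff t\le1\Big\}
\]
is attained. The function $\lambda$ is non-decreasing, and $\lambda(T)\le CT$. It is right-continuous by weak compactness of maximizers extended by zero. It is left-continuous because fields with compact support in $(0,T)$ are dense. If $\lambda(T)=1$, a maximizer lies in the kernel of $\cI_T\ge0$. So $\lambda(T)<1$ when no time in $(0,T]$ is conjugate, and the first assertion follows by continuity.

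Let now $T_1<T$ be conjugate, and extend a nonzero element $\zeta$ of the kernel of $\cI_{T_1}$ by zero. Then $\cI_T(\zeta)=0$. If $\cI_T\ge0$, then $\zeta$ lies in the kernel of $\cI_T$, that is,
\[
\int_0^T\big[(\varphi_{t*}\zeta',\varphi_{t*}\theta')_A-\omega(\zeta,\theta')\big]\diff t=0\qquad\text{for every }\theta\in H^1_0(0,T;H^s).
\]
Thus the functional $(\varphi_{t*}\zeta'_t,\varphi_{t*}\,\cdot\,)_A-\omega(\zeta_t,\cdot)$ is the same for a.e.\ $t$. It vanishes for $t>T_1$, hence for a.e.\ $t$. Applying it to $\zeta'_t$ gives $\|\zeta'_t\|_A\le C\|\zeta_t\|_A$. By Gr\"onwall's inequality $\zeta=0$, a contradiction.
\end{proof}

\section{The two-time flow of a Sobolev field}\label{s:flow}

In \cite{AS} the two-time formula is proved for locally Lipschitz coefficients and then used to derive Theorem~\ref{thm:AS}. Here we argue in the opposite direction and recover the formula for Sobolev fields. The uniqueness step is the familiar maximal function estimate of \cite{CDL}. We refer to \cite{ACF} for maximal flows under local bounds on the divergence, and to \cite{BB} for a decomposition into disjoint characteristics in the much rougher $BV$ setting.

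\subsection{Construction}
Let $v\in L^2H^1$, and fix Borel representatives of $v$ and $w=\dv v$. A \emph{gauge} for $v$ is a square integrable Borel function $g\colon[0,T]\times M\to[0,\infty]$ such that $|v|+|w|\le g$ everywhere and
\begin{equation}\label{eq:gauge}
|v_t(x)-v_t(y)|\le\big(g_t(x)+g_t(y)\big)|x-y|\qquad\text{for all }t\text{ and all }x\ne y .
\end{equation}
Gauges exist. Indeed, if $v_t\in H^1$, then \eqref{eq:gauge} holds at Lebesgue points of $v_t$ with a multiple of the maximal function of $|Dv_t|$ in place of $g_t$ \cite{Haj}. We add $|v|+|w|$ to this function and set $g=\infty$ on the remaining null set.

A \emph{regular curve} is a locally absolutely continuous map $y\colon J\to M$, defined on a relatively open interval $J\subset[0,T]$, such that $y'=v_t(y)$ a.e.\ and $t\mapsto g_t(y(t))$ is locally integrable on $J$. By \eqref{eq:gauge} and Gr\"onwall's inequality, two regular curves that meet at some time agree on their common interval. Hence at most one maximal regular curve passes through a given $(\tau,x)$. We denote it by $t\mapsto X_{\tau\to t}(x)$ and its interval by $I(\tau,x)$, with $I(\tau,x)=\emptyset$ if there is none. We put
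\[
E_{\tau\to t}\coloneqq\{x\in M:t\in I(\tau,x)\},
\]
and define $W_{\tau\to t}\colon E_{\tau\to t}\to(0,\infty)$ as in \eqref{eq:twotime}.

\begin{lemma}[Two-time flow]\label{le:flow}
Let $v\in L^2H^1$ and let $\eta$ be any representation of $v$.
\begin{enumerate}
\item For $\eta$-a.e.\ $\gamma$ and every $\tau\in O_\gamma$, the interval $I(\tau,x_\gamma(\tau))$ is the connected component of $O_\gamma$ containing $\tau$. On this interval
\[
x_\gamma(t)=X_{\tau\to t}(x_\gamma(\tau)),\qquad k_\gamma(t)=W_{\tau\to t}(x_\gamma(\tau))\,k_\gamma(\tau).
\]
\item For every $\tau$, after a null set of points $x$ is discarded, $I(\tau,x)$ is nonempty and $X_{\tau\to t}(x)$, $W_{\tau\to t}(x)$ are Borel in $(t,x)$. Changing the representatives or the gauge affects these objects only for a null set of $x$.
\item Formula \eqref{eq:twotime} holds for all $\tau,t\in[0,T]$.
\end{enumerate}
\end{lemma}

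\begin{proof}
By \eqref{eq:marg}, $\eta$-a.e.\ curve satisfies $\int_0^Tk_\gamma\,g_t(x_\gamma)^2\diff t<\infty$, in addition to \eqref{eq:char}. For such a curve, the restriction of $x_\gamma$ to a component $J$ of $O_\gamma$ is regular, and $(\log k_\gamma)'=w_t(x_\gamma)$ on $J$. At an endpoint of $J$ that does not belong to $J$ we have $k_\gamma\to0$. So $w_t(x_\gamma)$, and hence $g_t(x_\gamma)$, is not integrable there, and the restriction has no regular extension. This proves (1).

Let $\Gamma$ be a $\sigma$-compact set of full $\eta$-measure on which (1) holds. The set
\[
R_\tau\coloneqq\{x_\gamma(\tau):\gamma\in\Gamma,\ r_\gamma(\tau)>0\}
\]
is $\sigma$-compact, and it has full volume by \eqref{eq:marg}. Write $\Gamma_{\tau,t}$ for the set of $\gamma\in\Gamma$ with $r_\gamma>0$ on the closed interval between $\tau$ and $t$. By (1), the graph of $(t,x)\mapsto(X_{\tau\to t}(x),W_{\tau\to t}(x))$ over the points $x\in R_\tau$ is a continuous image of the $\sigma$-compact set $\{(t,\gamma):\gamma\in\Gamma_{\tau,t}\}$. Hence this map is Borel, with a Borel domain. The same $\eta$ and $\Gamma$ can be used for any two choices of representatives and gauge, and (2) follows.

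Finally, let $f\ge0$ be Borel. Using (1) and \eqref{eq:marg}, first at time $\tau$ and then at time $t$, we get
\[
\int_{E_{\tau\to t}}f(X_{\tau\to t})\,W_{\tau\to t}\diff x=\int_{\Gamma_{\tau,t}}f(x_\gamma(t))\,k_\gamma(t)\diff\eta=\int_{E_{t\to\tau}}f\diff x .\qedhere
\]
\end{proof}

The same computation shows that, for every representation $\eta$ of $v$,
\begin{equation}\label{eq:DF}
\cD_F(v)=\int_{\{\rmin>0\}}k_\gamma(T)\,F\big(x_\gamma(0),x_\gamma(T)\big)\diff\eta .
\end{equation}
Likewise, for $s\ge1$ and $v\in L^2H^s$,
\begin{equation}\label{eq:reach}
v\in\cV_T(h)\quad\Longleftrightarrow\quad x_\gamma(T)=h(x_\gamma(0))\ \text{ for $\eta$-a.e.\ $\gamma$ with }\rmin(\gamma)>0 .
\end{equation}

\begin{lemma}[Reduction to loops]\label{le:loop}
Let $u$ be a geodesic with flow $\varphi$, and let $v_t=u_t+\varphi_{t*}\xi_t$. If $v\in\cV_T(\varphi_T)$, then $\xi\in\cV_T(\id)$.
\end{lemma}

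\begin{proof}
A curve $y$ solves $y'=v_t(y)$ if and only if $z(t)\coloneqq\varphi_t^{-1}(y(t))$ solves $z'=\xi_t(z)$. This settles the smooth case. In general, if $g$ is a gauge for $v$, then $C(1+g_t\circ\varphi_t)$ is a gauge for $\xi$ when $C$ is large, by the chain rule. With these gauges, $y$ is regular if and only if $z$ is. So the two fields have the same set $E_{0\to T}$, and on it the flow of $\xi$ is $\varphi_T^{-1}\circ X_{0\to T}=\id$ a.e.
\end{proof}

\subsection{Stability}
The proof of the next result adapts the normalization and the limit argument of \cite[Section 5]{AS} to weakly converging fields.

\begin{proposition}[Lower semicontinuity]\label{prop:lsc}
Let $s>1$ and let $F\colon M\times M\to[0,\infty]$ be lower semicontinuous. If $v^n\rightharpoonup v$ in $L^2H^s$, then $\cD_F(v)\le\liminf_n\cD_F(v^n)$.
\end{proposition}

\begin{proof}
We may assume that the lower limit is a limit. Let $\eta^n$ be a representation of $v^n$. We discard the curves with $\rmax=0$, divide the radius of every other curve by $\rmax(\gamma)$, and multiply its weight by $\rmax(\gamma)^2$. This preserves \eqref{eq:char} and \eqref{eq:marg}, so we may assume that $\rmax=1$ $\eta^n$-a.e.

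By \eqref{eq:energy}, the integrals $\int\cF\diff\eta^n$ are bounded. So are the masses of $\eta^n$, because $\rmax^2\le2k_\gamma(0)+2T\cF$. The sets $\{\rmax\le1,\ \cF\le c\}$ of curves in $\fC[M]$ are compact by the Ascoli--Arzel\`a theorem. Hence a subsequence of $(\eta^n)$ converges narrowly to a measure $\eta$. This measure is concentrated on $AC^2$ curves with $\rmax\le1$, and it satisfies \eqref{eq:marg} with $\mu_t=\diff x$.

\step{Claim} The measure $\eta$ is a representation of $v$.

\step{Proof of the Claim} Fix $f\in C^\infty(M)$ and $t\in[0,T]$. For $z\in L^2H^1$ put
\[
Z^z(\gamma)\coloneqq k_\gamma(t)f(x_\gamma(t))-k_\gamma(0)f(x_\gamma(0))-\int_0^tk_\gamma(\tau)\dv(fz_\tau)(x_\gamma(\tau))\diff\tau .
\]
By \eqref{eq:char}, $Z^{v^n}=0$ $\eta^n$-a.e. By \eqref{eq:marg},
\begin{equation}\label{eq:Z}
\int|Z^z-Z^{\tilde z}|\diff\eta^n\le C\|z-\tilde z\|_{L^2H^1},
\end{equation}
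and the same bound holds for $\eta$. Since $s>1$, \eqref{eq:proj} shows that $\delta_j\coloneqq\sup_n\int|Z^{P_jv^n}|\diff\eta^n$ tends to zero as $j\to\infty$.

For fixed $j$, the functionals $Z^{P_jv^n}$ and $Z^{P_jv}$ are continuous and uniformly bounded on $\{\rmax\le1\}$. Their difference is
\[
\sum_{i\le j}\int_0^t\langle v_\tau-v^n_\tau,e_i\rangle\,k_\gamma(\tau)\dv(fe_i)(x_\gamma(\tau))\diff\tau .
\]
The first factors tend to zero weakly in $L^2(0,T)$, so the difference tends to zero uniformly on compact sets of curves. By tightness, $\int|Z^{P_jv}|\diff\eta\le\delta_j$. Letting $j\to\infty$ and using \eqref{eq:Z} for $\eta$, we find $Z^v=0$ $\eta$-a.e.

We apply this for rational $t$, with $f=1$ and with the coordinate functions of $\R^N$. For $\eta$-a.e.\ $\gamma$ we obtain
\[
k_\gamma'=k_\gamma\dv v_t(x_\gamma),\qquad(k_\gamma x_\gamma)'=k_\gamma'x_\gamma+k_\gamma v_t(x_\gamma),
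\]
which is \eqref{eq:char}.

\step{Conclusion} The set $\{\rmin>0\}$ is open. Hence the integrand in \eqref{eq:DF}, extended by zero, is non-negative and lower semicontinuous. The assertion follows from the narrow convergence.
\end{proof}

\section{Key tool: an isoperimetric inequality for loops}\label{s:iso}

\begin{proposition}[Isoperimetric inequality]\label{prop:iso}
Assume \eqref{eq:range}. Let $m\in\fX$ and $T>0$.
\begin{enumerate}
\item There is a constant $C_0$, depending only on $M$ and $A$, such that
\begin{equation}\label{eq:iso}
\Big|\int_0^T\langle m,\xi_t\rangle\diff t\Big|\le C_0\,T\,\|m\|_{C^1}\,\cA(\xi)\qquad\text{for every }\xi\in\cV_T(\id).
\end{equation}
\item Let $\xi^n\in\cV_T(\id)$ and let $\eps_n>0$ tend to zero. Assume that $\hat\xi^n\coloneqq\xi^n/\eps_n\rightharpoonup\zeta'$ in $L^2H^s$, where $\zeta\in H^1(0,T;H^s)$ and $\zeta_0=0$. Then $\zeta_T=0$ and
\begin{equation}\label{eq:expansion}
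\lim_{n\to\infty}\eps_n^{-2}\int_0^T\langle m,\xi^n_t\rangle\diff t=\int_0^T\langle m,\nabla_{\zeta'_t}\zeta_t\rangle\diff t .
\end{equation}
\end{enumerate}
\end{proposition}

Once (1) is proved, it gives $\langle m,\zeta_T\rangle=0$ for every $m\in\fX$, hence $\zeta_T=0$. So only \eqref{eq:iso} and \eqref{eq:expansion} need a proof. We note that, by Rellich's theorem,
\begin{equation}\label{eq:rellich}
\zeta^n\to\zeta\quad\text{strongly in }L^2H^{1/2},\qquad\text{where }\zeta^n_t\coloneqq\int_0^t\hat\xi^n_\tau\diff\tau .
\end{equation}

\subsection{The case $s\ge1$}

\begin{proof}[Proof of \eqref{eq:iso}]
Let $\eta$ be a representation of $\xi$. For a curve $\gamma=[x,r]$ put
\[
a(\gamma)\coloneqq\int_0^Tr|x'|\diff t,\qquad b(\gamma)\coloneqq\int_0^T|r'|\diff t,\qquad\Phi(\gamma)\coloneqq\int_0^Tr^2\,m(x)\cdot x'\diff t .
\]
By \eqref{eq:char}, \eqref{eq:marg} and \eqref{eq:energy},
\begin{equation}\label{eq:ab}
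\begin{gathered}
\int\Phi\diff\eta=\int_0^T\langle m,\xi_t\rangle\diff t,\\
\int a^2\diff\eta\le T\int_0^T\|\xi_t\|_{L^2}^2\diff t,\qquad\int b^2\diff\eta\le\frac T4\int_0^T\|\dv\xi_t\|_{L^2}^2\diff t .
\end{gathered}
\end{equation}
We split $r^2=(r^2-\rmin^2)+\rmin^2$ in the definition of $\Phi$. Since
\[
0\le r^2-\rmin^2\le2r(r-\rmin)\le2rb,
\]
the first part contributes at most $2\|m\|_\infty\,ab$ in absolute value. The second part is absent if $\rmin=0$. If $\rmin>0$, then $x(T)=x(0)$ for $\eta$-a.e.\ such curve by \eqref{eq:reach}. Thus $\int_0^Tx'\diff t=0$ in $\R^N$, and
\[
\rmin^2\Big|\int_0^Tm(x)\cdot x'\diff t\Big|=\rmin^2\Big|\int_0^T\big(m(x)-m(x(0))\big)\cdot x'\diff t\Big|\le\Lip(m)\Big(\rmin\int_0^T|x'|\diff t\Big)^2 .
\]
Therefore
\begin{equation}\label{eq:path}
|\Phi|\le2\|m\|_\infty\,ab+\Lip(m)\,a^2\qquad\eta\text{-a.e.}
\end{equation}
We integrate this bound and use \eqref{eq:ab}. Since $\|\xi_t\|_{L^2}+\|\dv\xi_t\|_{L^2}\le C\|\xi_t\|_A$, we obtain \eqref{eq:iso}.
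\end{proof}

\begin{proof}[Proof of \eqref{eq:expansion}]
Let $\eta^n$ be a representation of $\xi^n$. We write $X^n_t$, $W^n_t$ and $E^n$ for the objects $X_{0\to t}$, $W_{0\to t}$ and $E_{0\to T}$ of the field $\xi^n$. We single out the trajectories whose volume varies by at most a factor of four:
\[
\Gamma\coloneqq\{\gamma:0<\rmax(\gamma)\le2\rmin(\gamma)\},\qquad G_n\coloneqq\big\{x\in E^n:\max_tW^n_t(x)\le4\min_tW^n_t(x)\big\}.
\]
Thus $1/4\le W^n_t\le4$ on $G_n$. By Lemma~\ref{le:flow}(1), $\eta^n$-a.e.\ curve belongs to $\Gamma$ if and only if $r_\gamma(0)>0$ and $x_\gamma(0)\in G_n$. Let $\beta^n_t$ be the volume carried at time $t$ by the other curves, that is, $\int f\diff\beta^n_t\coloneqq\int_{\Gamma^c}f(x_\gamma(t))k_\gamma(t)\diff\eta^n$. Then
\begin{equation}\label{eq:good}
(X^n_t)_\sharp\big(W^n_t\one_{G_n}\diff x\big)=\diff x-\beta^n_t,\qquad\|f\circ X^n_t\|_{L^2(G_n)}\le2\|f\|_{L^2}.
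\end{equation}
In particular, $\sup_t\|X^n_t-\id\|_{L^2(G_n)}\le2\int_0^T\|\xi^n_t\|_{L^2}\diff t\le C\eps_n$.

\step{Claim 1} We have $\sup_t\beta^n_t(M)\le C\eps_n^2$ and $\int_{\Gamma^c}|\Phi|\diff\eta^n=o(\eps_n^2)$.

\step{Proof of Claim 1} Outside $\Gamma$ we have $\rmax\le2(\rmax-\rmin)\le2b$. So $\beta^n_t(M)\le4\int b^2\diff\eta^n\le C\eps_n^2$ by \eqref{eq:ab}. Choose $q>2$ with $H^1\subset L^q$. Since $\beta^n_t\le\diff x$, H\"older's inequality gives
\[
\int_{\Gamma^c}a^2\diff\eta^n\le T\int_0^T\!\!\int|\xi^n_t|^2\diff\beta^n_t\diff t\le T(C\eps_n^2)^{1-2/q}\int_0^T\|\xi^n_t\|_{L^q}^2\diff t=o(\eps_n^2).
\]
The claim now follows from \eqref{eq:path} and the Cauchy--Schwarz inequality.

\step{Claim 2} The maps $U^n_t\coloneqq\eps_n^{-1}\one_{G_n}(X^n_t-\id)$ converge to $\zeta$ strongly in $L^2((0,T)\times M;\R^N)$.

\step{Proof of Claim 2} We have $U^n_t=\int_0^t\one_{G_n}\hat\xi^n_\tau\circ X^n_\tau\diff\tau$, and $|M\setminus G_n|=\beta^n_0(M)\le C\eps_n^2$. We split $\hat\xi^n_\tau$ by means of $P_j$ and use \eqref{eq:good} together with $\|P_jz\|_{C^1}\le C_j\|z\|_{L^2}$. This gives
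\[
\big\|\one_{G_n}\hat\xi^n_\tau\circ X^n_\tau-\hat\xi^n_\tau\big\|_{L^2}\le3\|(1-P_j)\hat\xi^n_\tau\|_{L^2}+C_j'\,\eps_n\|\hat\xi^n_\tau\|_{L^2}.
\]
We integrate in $\tau$, and let first $n$ and then $j$ tend to infinity. By \eqref{eq:proj}, $\sup_t\|U^n_t-\zeta^n_t\|_{L^2}\to0$. We conclude by \eqref{eq:rellich}.

\step{Claim 3} Put $Sz\coloneqq m\dv z+Dm[z]$. The maps $Y^n_t\coloneqq\one_{G_n}W^n_t\,(S\hat\xi^n_t)\circ X^n_t$ converge to $S\zeta'$ weakly in $L^2((0,T)\times M;\R^N)$.

\step{Proof of Claim 3} We know that $S\hat\xi^n\rightharpoonup S\zeta'$ in $L^2$, and $(Y^n)$ is bounded in $L^2$ by \eqref{eq:good}. Let $f\colon[0,T]\times M\to\R^N$ be smooth. Replacing $f_t$ by $f_t\circ X^n_t$ causes an error $O(\eps_n)$, so \eqref{eq:good} yields
\[
\int_0^T\!\!\int_MY^n_t\cdot f_t\diff x\diff t=\int_0^T\!\!\int_MS\hat\xi^n_t\cdot f_t\,(\diff x-\diff\beta^n_t)\diff t+O(\eps_n).
\]
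The term with $\beta^n_t$ is $O(\eps_n)$ by Claim 1, and the claim follows.

\step{Conclusion} For a.e.\ $x\in G_n$, the function $t\mapsto W^n_t(x)\,m(X^n_t(x))$ is absolutely continuous with derivative $\eps_nY^n_t(x)$. Moreover, $X^n_t(x)-x$ vanishes at $t=0$ and at $t=T$. Integrating by parts in time, we find
\[
\int_\Gamma\Phi\diff\eta^n=\int_{G_n}\int_0^TW^n_t\,m(X^n_t)\cdot\partial_tX^n_t\diff t\diff x=-\eps_n^2\int_0^T\!\!\int_MY^n_t\cdot U^n_t\diff x\diff t .
\]
By \eqref{eq:ab} and the three claims, the limit in \eqref{eq:expansion} exists and equals
\[
-\int_0^T\!\!\int_M\big(m\dv\zeta'+\nabla_{\zeta'}m\big)\cdot\zeta\diff x\diff t=\int_0^T\langle m,\nabla_{\zeta'}\zeta\rangle\diff t .
\]
The last step is the divergence theorem for the field $(m\cdot\zeta)\zeta'$.
\end{proof}

\subsection{The circle with $1/2<s<1$}
Let $M=\R/\ell\Z$. For a continuous function $f$ on $M$ and $q\ge1$ put
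\[
\|f\|_{V^q}\coloneqq\|f\|_\infty+\sup\Big(\sum_i|f(x_{i+1})-f(x_i)|^q\Big)^{1/q},
\]
where the supremum runs over all $x_0<\dots<x_n=x_0+\ell$. This norm does not change when $f$ is composed with an orientation-preserving diffeomorphism. Young's inequality \cite{You} states that
\begin{equation}\label{eq:young}
\Big|\int_Mf\,\partial_xg\diff x\Big|\le C_q\|f\|_{V^q}\|g\|_{V^q}\qquad\text{for smooth }f,g\text{ and }1\le q<2 .
\end{equation}
Put $p\coloneqq1/s\in(1,2)$. On an interval $J$, the oscillation of $f$ is at most $C|J|^{s-1/2}[f]_{H^s(J)}$, where $[\,\cdot\,]_{H^s(J)}$ is the Gagliardo seminorm. The square of this seminorm is superadditive in $J$, and $p(s-1/2)=1-p/2$. So H\"older's inequality gives the known embedding \cite{FV}
\begin{equation}\label{eq:embed}
\|f\|_{V^p}\le C\|f\|_{H^s}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:iso}]
Now $\xi$ is smooth. We lift its flow to $\R$ as $\chi_t=\id+U_t$, where $U_t=\int_0^t\xi_\tau\circ\chi_\tau\diff\tau$ is periodic. By the invariance of the norm and by \eqref{eq:embed},
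\[
\sup_t\|U_t\|_{V^p}\le L\coloneqq\int_0^T\|\xi_t\|_{V^p}\diff t\le C\sqrt{T\cA(\xi)} .
\]
A change of variables gives
\begin{equation}\label{eq:circle}
\int_0^T\langle m,\xi_t\rangle\diff t=\int_M\int_x^{x+U_T(x)}m(y)\diff y\diff x+\int_0^T\!\!\int_M\big((m\xi_t)\circ\chi_t\big)\,\partial_xU_t\diff x\diff t .
\end{equation}
Since $U_T$ takes values in $\ell\Z$, the first term on the right vanishes if $L<\ell$. Otherwise it is bounded by $\ell L\|m\|_\infty\le L^2\|m\|_\infty$. The second term is bounded by $C\|m\|_{C^1}L^2$, by \eqref{eq:young} and the invariance of the norm. This proves \eqref{eq:iso}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:expansion}]
Let $\chi^n_t=\id+U^n_t$ be the lifted flow of $\xi^n$, and fix $q\in(p,2)$. For $f\in H^s$ we have
\[
\|f\circ\chi^n_t-f\|_\infty\le C\eps_n^{s-1/2}\|f\|_{H^s},\qquad\|f\circ\chi^n_t-f\|_{V^p}\le C\|f\|_{H^s}.
\]
The elementary inequality $\|f\|_{V^q}\le C\|f\|_{V^p}^{p/q}\|f\|_\infty^{1-p/q}$ then yields
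\[
\|f\circ\chi^n_t-f\|_{V^q}\le\delta_n\|f\|_{H^s},
\]
with $\delta_n\to0$ independent of $f$ and $t$. We apply this to $\hat\xi^n_t$ and to $m\hat\xi^n_t$. In particular $\sup_t\|U^n_t/\eps_n-\zeta^n_t\|_{V^q}\to0$. For large $n$ the first term on the right of \eqref{eq:circle} vanishes, so \eqref{eq:young} gives
\[
\eps_n^{-2}\int_0^T\langle m,\xi^n_t\rangle\diff t=\int_0^T\!\!\int_Mm\,\hat\xi^n_t\,\partial_x\zeta^n_t\diff x\diff t+o(1).
\]
Here $m\hat\xi^n\rightharpoonup m\zeta'$ in $L^2H^{1/2}$, while $\partial_x\zeta^n\to\partial_x\zeta$ strongly in $L^2H^{-1/2}$ by \eqref{eq:rellich}. This proves \eqref{eq:expansion} and completes the proof of Proposition~\ref{prop:iso}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:exist}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=Au_0$. We write every competitor as $v_t=u_t+\varphi_{t*}\xi_t$. Then $\xi\in\cV_T(\id)$ by Lemma~\ref{le:loop}, and $\cA(\xi)\le\Lambda^2\cA(v-u)$. Claim 1 below gives item (1), Claims 2 and 3 give item (2), and Claim 4 gives item (3).

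\step{Claim 1} Inequality \eqref{eq:main} holds with $K\coloneqq2C_0\Lambda^2\|Au_0\|_{C^1}$. If $KT<1$, then $\sd(\id,\varphi_T)=T\|u_0\|_A$.

\step{Proof of Claim 1} The inequality follows by inserting \eqref{eq:iso} into \eqref{eq:identity}. If $KT<1$, then $u$ minimizes $\cA$ among smooth fields with the same endpoint. Since $\|u_t\|_A$ is constant, \eqref{eq:dist} gives the value of the distance.

\step{Claim 2} If no time in $(0,T]$ is conjugate, then the first assertion of (2) holds.

\step{Proof of Claim 2} Otherwise there are $v^n\in\cV_T(\varphi_T)$ with
\[
0<\eps_n^2\coloneqq\cA(v^n-u)<\frac1n,\qquad\cA(v^n)-\cA(u)<\frac{\eps_n^2}n .
\]
Along a subsequence, $\xi^n/\eps_n\rightharpoonup\zeta'$ in $L^2H^s$, where $\zeta_0=0$. By weak lower semicontinuity, $\int_0^T\|\varphi_{t*}\zeta'_t\|_A^2\diff t\le1$. Proposition~\ref{prop:iso}(2) shows that $\zeta\in H^1_0(0,T;H^s)$. Together with \eqref{eq:identity} and \eqref{eq:index}, it also gives
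\[
0\ge\lim_{n\to\infty}\frac{\cA(v^n)-\cA(u)}{\eps_n^2}=1-Q(\zeta).
\]
Hence $\zeta\ne0$ and $\cI_T(\zeta)\le0$, which contradicts Lemma~\ref{le:conj}.

\step{Claim 3} Let $v^n\in\cV_T(\varphi_T)$ be smooth fields with flows $\psi^n$. If $\cA(v^n)\le\cA(u)$ and $\sup_t\sd(\psi^n_t,\varphi_t)\to0$, then $\cA(v^n-u)\to0$.

\step{Proof of Claim 3} The actions $\cA(\xi^n)$ are bounded. The flow of $\xi^n$ is $\chi^n_t=\varphi_t^{-1}\circ\psi^n_t$, and
\[
\sup_t\sd(\chi^n_t,\id)\le\Lambda\sup_t\sd(\psi^n_t,\varphi_t)\to0 .
\]
Divide $[0,T]$ into intervals of equal length $\Delta$, and let $[t_1,t_2]$ be one of them. By \eqref{eq:dist}, there are smooth fields on an interval of length $\Delta$ that take $\chi^n_{t_2}$ back to $\chi^n_{t_1}$ and whose actions tend to zero. Appending such a field to $\xi^n|_{[t_1,t_2]}$ produces, after a shift in time, an element of $\cV_{2\Delta}(\id)$. By \eqref{eq:iso},
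\[
\Big|\int_{t_1}^{t_2}\langle m,\xi^n_t\rangle\diff t\Big|\le2C_0\Delta\|m\|_{C^1}\int_{t_1}^{t_2}\|\xi^n_t\|_A^2\diff t+o(1)\qquad\text{as }n\to\infty .
\]
We sum over the intervals, let $n\to\infty$, and then let $\Delta\to0$. This shows that $\int_0^T\langle m,\xi^n_t\rangle\diff t\to0$, and the claim follows from \eqref{eq:identity}.

If no time in $(0,T]$ is conjugate, Claim 2 now forces $v^n=u$ for large $n$. This proves the second assertion of (2), after decreasing $\eps$.

\step{Claim 4} Item (3) holds.

\step{Proof of Claim 4} By Lemma~\ref{le:conj} and density, $\cI_T(\zeta)<0$ for some $\zeta\in C^\infty_c((0,T);\fX)$. For small $\eps$, the maps $\chi^\eps_t(x)\coloneqq\exp_x(\eps\zeta_t(x))$ form a loop of diffeomorphisms. Its velocity field is $\xi^\eps=\eps\zeta'+O(\eps^2)$ in every $C^k$ norm. The field $v^\eps_t\coloneqq u_t+\varphi_{t*}\xi^\eps_t$ has flow $\varphi_t\circ\chi^\eps_t$, so it belongs to $\cV_T(\varphi_T)$. By \eqref{eq:identity} and \eqref{eq:expansion},
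\[
\cA(v^\eps)-\cA(u)=\eps^2\,\cI_T(\zeta)+o(\eps^2),
\]
which is negative for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We may assume that the infimum is finite. A minimizing sequence is then bounded in $L^2H^s$. By Proposition~\ref{prop:lsc} and the weak lower semicontinuity of $\cA$, each of its weak limit points is a minimizer. For the last assertion, take $F(x,y)=0$ if $y=h(x)$ and $F(x,y)=\infty$ otherwise. By \eqref{eq:DF} and \eqref{eq:reach}, $\cD_F$ vanishes on the nonempty set $\cV_T(h)$ and is infinite elsewhere. In particular, $\cV_T(h)$ is sequentially weakly closed.
\end{proof}

Combining these results, we recover an alternative familiar from finite dimensions: a geodesic can stop minimizing only because of a conjugate point or of a second path that is at least as good.

\begin{corollary}[Cut time]
Let $s>1$ and let $u$ be a geodesic on $[0,T_0]$. Let $T_*>0$ be the supremum of the times $T\le T_0$ for which $u$ is the unique minimizer in $\cV_T(\varphi_T)$. If $T_*<T_0$, then either $T_*$ is conjugate, or there is $v\in\cV_{T_*}(\varphi_{T_*})\setminus\{u\}$ with $\cA(v)\le\cA(u)$.
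\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(3), no time before $T_*$ is conjugate. Suppose that $T_*$ is not conjugate either. By Lemma~\ref{le:conj}, there is $T>T_*$ such that $(0,T]$ contains no conjugate time. Choose $T_n\in(T_*,T)$ with $T_n\to T_*$, and $v^n\in\cV_{T_n}(\varphi_{T_n})\setminus\{u\}$ with $\cA(v^n)\le\cA(u)$ on $[0,T_n]$.

Extend $v^n$ by $u$ to $[0,T]$. The gauge can be taken constant on the added interval, so $v^n\in\cV_T(\varphi_T)$. By Theorem~\ref{thm:main}(2), $\cA(v^n-u)\ge\eps$. A weak limit point $v$ lies in $\cV_T(\varphi_T)$, satisfies $\cA(v)\le\cA(u)$, and equals $u$ after time $T_*$. If $v=u$, the bound $\cA(v^n)\le\cA(u)$ would make the convergence strong, which is impossible. So the restriction of $v$ to $[0,T_*]$ has the required properties.
\end{proof}

\begin{remark}[Other metrics and constraints]
For smooth competitors, the proof of \eqref{eq:main} through \eqref{eq:path} uses only conservation of momentum and the bound $\|\xi\|_{L^2}+\|\dv\xi\|_{L^2}\le C\|\varphi_{t*}\xi\|_A$. It therefore applies to every symmetric $A$ whose norm dominates the $H(\dv)$ norm. In particular, it gives on every closed manifold the short-time minimality among smooth paths that was proved in \cite{GNV} on convex domains.

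The endpoint condition can also be weakened. Suppose that $Au_0=P\,\nabla I_0$ with smooth functions $P$ and $I_0$, as in image matching. Then the estimate before \eqref{eq:path} needs only $I_0(x(T))=I_0(x(0))$, because in that case
\[
\int_0^Tm(x)\cdot x'\diff t=\int_0^T\big(P(x)-P(x(0))\big)\,\frac{\diff}{\diff t}I_0(x)\diff t .
\]
Hence, for $s\ge1$ and short times, $u$ minimizes among all smooth fields whose flow satisfies $I_0\circ\psi_T^{-1}=I_0\circ\varphi_T^{-1}$.
\end{remark}

\begin{remark}[On the assumption $s>1$]
Theorem~\ref{thm:exist} fails for $s=1$. In Example~\ref{ex}, let $\ell\ge4\pi$ and let $h$ be the rotation by $\ell/2$. We saw that the infimum of $\cA$ over $\cV_1(h)$ is at most $\pi^2\ell$. Let $\eta$ represent some $v\in\cV_1(h)$. By \eqref{eq:energy} and \eqref{eq:marg},
\[
\cA(v)-\pi^2\ell=\int\!\!\int_0^1\big(r^2|x'|^2+4|r'|^2-\pi^2r^2\big)\diff t\diff\eta .
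\]
If $\rmin=0$, then $4\int|r'|^2\ge\pi^2\int r^2$ by Wirtinger's inequality. Since $h$ preserves volume, \eqref{eq:twotime} shows that $W_{0\to1}=1$ a.e.\ on $E_{0\to1}$. So $\eta$-a.e.\ curve with $\rmin>0$ has $r(0)=r(1)$ and $\int|x'|\ge\ell/2\ge2\pi$. For such a curve,
\[
\int_0^1\big(r^2|x'|^2+4|r'|^2\big)\diff t\ge4\pi^2\int_0^1\big(\rmin^2+(r-\rmin)^2\big)\diff t\ge2\pi^2\int_0^1r^2\diff t .
\]
Thus $\cA(v)\ge\pi^2\ell$. Equality would force $v=0$, which does not belong to $\cV_1(h)$. So the infimum is not attained.

On the other hand, the Sobolev embedding gives $\sd(\id,h)\ge c\,\ell$, with $c>0$ independent of $\ell\ge4\pi$. For large $\ell$, the relaxed infimum $\pi^2\ell$ is therefore strictly smaller than the classical one, $\sd(\id,h)^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} S.~Almi and G.~E.~Sodini, \emph{A Lagrangian superposition principle for the continuity equation with reaction}, arXiv:2609.11300 (2026).

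\bibitem{ACF} L.~Ambrosio, M.~Colombo and A.~Figalli, \emph{Existence and uniqueness of maximal regular flows for non-smooth vector fields}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{BBCEK} M.~Bauer, M.~Bruveris, E.~Cismas, J.~Escher and B.~Kolev, \emph{Well-posedness of the EPDiff equation with a pseudo-differential inertia operator}, J. Differential Equations 269 (2020).

\bibitem{BBHM} M.~Bauer, M.~Bruveris, P.~Harms and P.~W.~Michor, \emph{Geodesic distance for right invariant Sobolev metrics of fractional order on the diffeomorphism group}, Ann. Global Anal. Geom. 44 (2013).

\bibitem{BMTY} M.~F.~Beg, M.~I.~Miller, A.~Trouv\'e and L.~Younes, \emph{Computing large deformation metric mappings via geodesic flows of diffeomorphisms}, Int. J. Comput. Vis. 61 (2005).

\bibitem{BB} S.~Bianchini and P.~Bonicatto, \emph{A uniqueness result for the decomposition of vector fields in $\R^d$}, Invent. Math. 220 (2020).

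\bibitem{BCFR} K.~Bredies, M.~Carioni, S.~Fanzon and F.~Romero, \emph{A superposition principle for the inhomogeneous continuity equation with Hellinger--Kantorovich-regular coefficients}, Comm. Partial Differential Equations 47 (2022).

\bibitem{Bre} Y.~Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989).

\bibitem{BV} M.~Bruveris and F.-X.~Vialard, \emph{On completeness of groups of diffeomorphisms}, J. Eur. Math. Soc. 19 (2017).

\bibitem{CK} A.~Constantin and B.~Kolev, \emph{Geodesic flow on the diffeomorphism group of the circle}, Comment. Math. Helv. 78 (2003).

\bibitem{CDL} G.~Crippa and C.~De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

\bibitem{DNTV} S.~Di Marino, A.~Natale, R.~Tahraoui and F.-X.~Vialard, \emph{Metric completion of $\mathrm{Diff}([0,1])$ with the $H^1$ right-invariant metric}, arXiv:1906.09139 (2019).

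\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970).

\bibitem{EK} J.~Escher and B.~Kolev, \emph{Right-invariant Sobolev metrics of fractional order on the diffeomorphism group of the circle}, J. Geom. Mech. 6 (2014).

\bibitem{FV} P.~Friz and N.~Victoir, \emph{A variation embedding theorem and applications}, J. Funct. Anal. 239 (2006).

\bibitem{GNV} T.~Gallou\"et, A.~Natale and F.-X.~Vialard, \emph{Generalized compressible flows and solutions of the $H(\mathrm{div})$ geodesic problem}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem{GV} T.~Gallou\"et and F.-X.~Vialard, \emph{The Camassa--Holm equation as an incompressible Euler equation: a geometric point of view}, J. Differential Equations 264 (2018).

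\bibitem{Haj} P.~Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem{JM} R.~L.~Jerrard and C.~Maor, \emph{Vanishing geodesic distance for right-invariant Sobolev metrics on diffeomorphism groups}, Ann. Global Anal. Geom. 55 (2019).

\bibitem{KLMP} B.~Khesin, J.~Lenells, G.~Misio\l ek and S.~C.~Preston, \emph{Geometry of diffeomorphism groups, complete integrability and geometric statistics}, Geom. Funct. Anal. 23 (2013).

\bibitem{LMS} M.~Liero, A.~Mielke and G.~Savar\'e, \emph{Optimal entropy-transport problems and a new Hellinger--Kantorovich distance between positive measures}, Invent. Math. 211 (2018).

\bibitem{MM} P.~W.~Michor and D.~Mumford, \emph{Vanishing geodesic distance on spaces of submanifolds and diffeomorphisms}, Doc. Math. 10 (2005).

\bibitem{MP} G.~Misio\l ek and S.~C.~Preston, \emph{Fredholm properties of Riemannian exponential maps on diffeomorphism groups}, Invent. Math. 179 (2010).

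\bibitem{You} L.~C.~Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).

\end{thebibliography}

\end{document}
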